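\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\ug}{\underline{\mathfrak g}}
\newcommand{\p}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\vol}{vol}

\title{Integrality of local character expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For any connected reductive group over any $p$-adic field, we attach to each nilpotent orbit a representation of a compact open subgroup. We show that every representation of finite length is, near the identity, an integer combination of these. We determine which combinations of nilpotent orbital integrals give characters of compact open subgroups, and we bound the denominators of all coefficients of the local character expansion. For large $p$ the decomposition holds on every Moy--Prasad subgroup beyond the depth, and the Ciubotaru--Okada description of the leading terms extends to a closed formula for every coefficient.
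\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $F$ be a finite extension of $\mathbb Q_p$ with residue field $\mathbb F_q$. Let $G$ be the group of $F$-points of a connected reductive $F$-group $\mathbb G$, let $\g$ be its Lie algebra, and let $\cN\subset\g^*$ be the nilpotent cone. We order the finite set $\cN/G$ by closure in the $p$-adic topology. Each orbit $\cO$ carries an invariant measure $\mu_\cO$, normalised as in \cite[I.8]{MW}. Let $J$ be the complex span of these measures. For $T\in J$ and a test function $\phi$ supported near $1\in G$, put
$$\Theta_T(\phi)=T(\FT(\phi\circ\exp)).$$
By Howe \cite{How74} and Harish-Chandra \cite[Theorem 16.2]{HC}, the character of a smooth complex representation $\pi$ of finite length agrees near $1$ with $\Theta_{T_\pi}$ for a unique element
\begin{equation}\label{eq:lce}
T_\pi=\sum_{\cO\in\cN/G}c_\cO(\pi)\mu_\cO\in J.
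\end{equation}
This is the \emph{local character expansion}. The maximal orbits with $c_\cO(\pi)\neq0$ form the \emph{wave front set} $\WF(\pi)$.

Most of what is known in general concerns these leading terms. Their coefficients are dimensions of degenerate Whittaker spaces \cite{MW,Var}. Deng \cite{Deng} has shown that the orbits below $\WF(\pi)$ are exactly those carrying a generalised Whittaker model. For large $p$, Ciubotaru and Okada \cite{CO}, extending work of Barbasch and Moy \cite{BM}, describe $\WF(\pi)$ by asymptotic cones in graded Lie algebras over $\mathbb F_q$.

The other coefficients are rational \cite[\S7]{Var}. For large $p$, Tsai \cite{TsB} expresses them through multiplicities of degenerate Moy--Prasad types, by inverting a triangular matrix of orbital integrals. More is known for particular groups. For $GL_n(D)$, Henniart and Vign\'eras \cite{HV}, following Howe, prove that near $1$ every $\pi$ is an integer combination of the representations $\mathrm{Ind}_P^G1$. They ask how far the restriction of $\pi$ to a small subgroup can be controlled for general $G$. Nevins \cite{Nev} obtains an integral expansion for $SL_2$, using representations of compact subgroups attached to nilpotent orbits (see also \cite{HV2}). She poses the problem of extending it to a large class of groups.

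The purpose of this paper is to prove such an integral expansion for every $\mathbb G$ and every $p$, and to extend the main theorem of \cite{CO} from the leading orbits to the whole of \eqref{eq:lce}.

\subsection{Statement of main results}
The first three theorems need no hypothesis on $p$. Let $\Z_{(p)}$ be the ring of rational numbers with denominator prime to $p$. Proposition \ref{prop:basis} shows that for each $\cO$ there is a unique measure
\begin{equation}\label{eq:nu}
\nu_\cO=\mu_\cO+\sum_{\cO'<\cO}a_{\cO,\cO'}\mu_{\cO'},\qquad a_{\cO,\cO'}\in\Z_{(p)}\cap[0,1),
\end{equation}
whose values on compact open subsets of $\g^*$ lie in $\Z[1/p]$.

\begin{theorem}[Corollary \ref{cor:branch}]\label{thm:A}
There are a compact open subgroup $K\subset G$ and admissible representations $\tau_\cO$ of $K$, with characters $\Theta_{\nu_\cO}$, that have the following property. For every $\pi$ of finite length there are unique integers $n_\cO(\pi)$ such that
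$$\pi|_{K'}=\sum_{\cO\in\cN/G}n_\cO(\pi)\,\tau_\cO|_{K'}$$
as virtual representations, for all sufficiently small open subgroups $K'\subset K$. The maximal orbits with $n_\cO(\pi)\ne0$ are those of $\WF(\pi)$, and for them $n_\cO(\pi)=c_\cO(\pi)$.
\end{theorem}

The next result shows that restriction to small subgroups can impose no further condition on the coefficients.

\begin{theorem}[Theorem \ref{thm:main}]
Let $T=\sum n_\cO\nu_\cO\in J$. Then $\Theta_T$ is a virtual character of some compact open subgroup if and only if all $n_\cO$ are integers. It is a character of some compact open subgroup if and only if, in addition, $n_\cO>0$ for every $\cO$ that is maximal subject to $n_\cO\neq0$.
\end{theorem}

\begin{theorem}[Corollary \ref{cor:denom}]
Let $\pi$ have finite length, let $\cO$ be any nilpotent orbit, and let
$\Delta=\{\dim\cO'-\dim\cO:\cO'>\cO,\ c_{\cO'}(\pi)\ne0\}$. Then
$$c_\cO(\pi)\prod_{j\in\Delta}(q^j-1)\in\Z.$$
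In particular the denominators in \eqref{eq:lce} are prime to $p$ and bounded independently of $\pi$.
\end{theorem}

For the last two results we take $p$ large in terms of the absolute root datum of $\mathbb G$ and the ramification index of $F$ (Hypothesis \ref{hyp:p}). Let $\mathscr B$ be the enlarged building of $G$. Let $G_{x,r}$ and $\g_{x,r}$ be the Moy--Prasad filtrations, put $\ug_{x,r}=\g_{x,r}/\g_{x,r^+}$, and identify $\g^*$ with $\g$. Let $\pi$ be irreducible of depth $\rho\geq0$.

\begin{theorem}[Theorem \ref{thm:sharp}]\label{thm:D}
For every $x\in\mathscr B$, the distribution $\Theta_{\nu_\cO}$ is the character of an admissible representation $\tau_{x,\cO}$ of $G_{x,0^+}$, and
$$\pi|_{G_{x,\rho^+}}=\sum_\cO n_\cO(\pi)\,\tau_{x,\cO}|_{G_{x,\rho^+}}.$$
\end{theorem}

Now let $r>0$ with $r\ge\rho$. Let $\underline e\in\ug_{x,-r}$ be nilpotent, with DeBacker lift $\cO$. Put $\Sigma=\underline e+\ug_{x,-r}(\le0)$, where the grading comes from an $\mathfrak{sl}_2$-triple. Let $\varpi$ be a uniformiser, and let $W_k$ be the total multiplicity in $\pi$ of the characters of $G_{x,r+2k}$ indexed by $\varpi^{-2k}\Sigma$. The main theorem of \cite{CO} says that $\WF(\pi)$ consists of the maximal $\cO$ for which $W_0\neq0$, as $(x,\underline e)$ varies.

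\begin{theorem}[Theorem \ref{thm:formula}]\label{thm:E}
Let $2b=\dim\mathbb G-\operatorname{rank}\mathbb G-\dim\cO$, and let $\kappa$ be the integer defined in \eqref{eq:kappa}. Whether or not $\cO$ is maximal,
\begin{equation}\label{eq:formula}
c_\cO(\pi)=\frac{q^{-\kappa}}{\prod_{i=1}^b(q^{2i}-1)}\sum_{k=0}^b(-1)^kq^{(b-k)(b-k+1)-k\dim\cO}\binom bk_{q^2}W_k .
\end{equation}
\end{theorem}

This formula uses the $b+1$ depths $r,r+2,\dots,r+2b$, but only one point $x$ and no orbital integrals. It follows from homogeneity and a volume computation. The main work lies in Theorems \ref{thm:A} and \ref{thm:D}, where powers of $p$ must be kept out of the denominators.

For this we give integral versions of two known descent arguments. The first is the contraction argument in Howe's finiteness theorem \cite{How74,HC}. The second is the descent in the building due to Waldspurger and DeBacker \cite{Wal,DeBa}; Tsai \cite{TsB} uses a related descent to obtain relations over $\Z[1/p]$ between degenerate types. We weight each coset by the dimension of the representation that Kirillov theory attaches to it. Every step of either descent then has positive integer coefficients.

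Our results do not contain those of \cite{HV,HV2,Nev} in full. Those papers allow fields of positive characteristic, and their representations are defined on $G$ or on maximal compact subgroups. Working on $G_{x,0^+}$ instead was suggested in \cite[\S1]{Nev}. Section \ref{sec:ex} shows that the lower terms in \eqref{eq:nu} are needed, and that the denominators do depend on $q$.

\medskip
\noindent{\bf Notation.}
Let $\mathfrak O$ be the ring of integers of $F$, let $\p=\varpi\mathfrak O$, and let $e_F$ be the ramification index of $F/\mathbb Q_p$. The valuation of $\varpi$ is $1$. Lattices are $\mathfrak O$-lattices, and rank means absolute rank. Fix a character $\chi$ of $F$ that is trivial on $\p$ but not on $\mathfrak O$. Put $\chi_\xi=\chi\circ\xi$ for $\xi\in\g^*$, and $\FT(\phi)(\xi)=\int_\g\chi_\xi\phi$. The Haar measures on $\g$ and $G$ correspond under $\exp$ near $0$. The stabiliser of $\xi$ in $\g$ is $\g_\xi$. We write $T(C)$ for $T(1_C)$, and $\mathbb N_0$ for the non-negative integers.

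\section{Preliminaries}
Nilpotent orbits are locally closed, and $\cO'<\cO$ implies $\dim\cO'<\dim\cO$. The measure $\mu_\cO$ is given on the tangent space $\g/\g_\xi$ at $\xi\in\cO$ by the Haar measure that is self-dual for $\chi(\xi([X,Y]))$. It is finite on compact subsets of $\g^*$ \cite{Rao}. Since $\varpi^2\cO=\cO$, the definition gives
\begin{equation}\label{eq:hom}
\mu_\cO(\varpi^{-2}C)=q^{\dim\cO}\mu_\cO(C).
\end{equation}

An invariant distribution $\Theta$ on a compact open subgroup $K$ is a sum $\sum_\sigma\langle\theta_\sigma,\Theta\rangle\theta_\sigma$ over the irreducible characters of $K$, where $\langle\phi,\Theta\rangle=\Theta(\overline\phi)/\vol(K)$. We call $\Theta$ a \emph{virtual character} if these multiplicities lie in $\Z$, and a \emph{character} if they lie in $\mathbb N_0$. Both properties pass to open subgroups. Characters correspond to isomorphism classes of admissible representations of $K$.

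\subsection{Lattices}
Fix an invariant open neighbourhood $\mathfrak U$ of $0\in\g$ on which $\exp$ is an equivariant analytic open embedding, and on which
$$\Ad(\exp X)=1+\ad(X)u_X,\qquad u_X=\sum_{j\ge0}\frac{(\ad X)^j}{(j+1)!}.$$
In particular $\ad X$ is topologically nilpotent for $X\in\mathfrak U$. Write $X*Y$ for the Campbell--Hausdorff series.

\begin{definition}
Let $L\subset\g$ be a lattice and let $\xi\in\g^*$.
\begin{enumerate}
\item $L$ is \emph{good} if $[L,L]\subset L\subset\mathfrak U$, the set $K_L=\exp L$ is a group with product given by $*$, and $u_X(L)=L$ for all $X\in L$. It is \emph{small} if $[L,L]\subset p^4L$ and $\frac12L$ is good.
\item For good lattices $M\subset L$, write $M\lhd L$ if $[X,M]\subset M$ and $u_X(M)=M$ for all $X\in L$.
\item Put $L^\perp=\{\eta\in\g^*:\eta(L)\subset\p\}$ and
$$L(\xi)=\{X\in L:\xi([X,L])\subset\p\},\qquad d(L,\xi)=[L:L(\xi)]^{1/2}.$$
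\item Define a linear form $m(L,\xi)$ on $J$ by
$$m(L,\xi)(T)=d(L,\xi)\,T(\xi+L^\perp).$$
It depends only on $\xi+L^\perp$, and $m(gL,g\xi)=m(L,\xi)$ for $g\in G$.
\item The image of $L$ in $\g/\g_\xi$ is an orthogonal sum of planes $\mathfrak OX_i+\mathfrak OY_i$ with $\xi([X_i,Y_i])=\varpi^{1-a_i}$. The integers $a_i$ are the \emph{exponents} of $(L,\xi)$. Thus $d(L,\xi)=\prod_iq^{\max(a_i,0)}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:est}
\leavevmode
\begin{enumerate}
\item A sublattice $P$ of a good lattice is good if $[P,P]\subset p^2P$. For any lattices $M\subset L$ and all large $n$, the lattice $\varpi^nL$ is small and $\varpi^nM\lhd\varpi^nL$.
\item Suppose that $p\ge e_F\dim\mathbb G+2$ and that $L$ is good. Every Lie sublattice $P\subset L$ is good, and $X*Y\in X+Y+[P,P]$ for $X,Y\in P$. If $X\in L$ and $\ad X$ preserves a lattice $M$, then so does $v_X=\sum_{k\ge2}(\ad X)^{k-2}/k!$, and $u_X(M)=M$.
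\end{enumerate}
\end{lemma}
\begin{proof}
Put $\ell_k=\lfloor(k-1)/(p-1)\rfloor$. We have $p^{\ell_k}/k!\in\Z_{(p)}$. Also, $p^{\ell_k}$ times the degree $k$ term of $X*Y$ is a $\Z_{(p)}$-combination of iterated brackets \cite[II, \S8]{Bou}. These bounds give the first assertion of (1). They also give the second, because for large $n$ the lattice $\frac12\varpi^nL$ is good and $[\varpi^nL,\varpi^nL]\subset p^4\varpi^nM$.

For (2), apply Engel's theorem to $P/\varpi P$. It shows that a product of $\dim\mathbb G$ operators $\ad X$, with $X\in P$, maps $P$ into $\varpi P$. So a product of $p-2$ of them maps $P$ into $pP$. Likewise $(\ad X)^{p-2}M\subset pM$. Since $\lfloor(k-2)/(p-2)\rfloor\ge\ell_k$ for $k\ge2$, the assertions about $X*Y$ and $v_X$ follow. Finally $u_X-1=\ad(X)v_X$ is a topologically nilpotent endomorphism of $M$.
\end{proof}

\begin{lemma}\label{lem:orbit}
Let $L$ be good.
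\begin{enumerate}
\item If $M\lhd L$, the stabiliser of $\xi+M^\perp$ in $K_L$ is $\exp N$, where
\begin{equation}\label{eq:N}
N=\{X\in L:\xi([X,M])\subset\p\}.
\end{equation}
\item The $K_L$-orbit of $\xi$ in $\g^*/L^\perp$ has $d(L,\xi)^2$ elements. Hence
$$m(L,\xi)(T)=T(K_L\xi+L^\perp)/d(L,\xi).$$
\item If $\xi\in\cO$ and $(L,\xi)$ has exponents $a_i$, then $\mu_\cO(K_L\xi)=\prod_iq^{a_i}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $(\Ad(\exp X)-1)M=[X,M]$. The Jacobian of $\exp$ at $X\in L$ is $|\det u_{-X}|=1$. So $\exp:L\to K_L$ preserves measure, and indices of subgroups may be computed in $L$. Now (2) is the case $M=L$ of (1).

In the same way, the stabiliser of $\xi$ in $K_L$ is $\exp(L\cap\g_\xi)$, and $\exp$ preserves measure on $L\cap\g_\xi$. So $\mu_\cO(K_L\xi)$ is the self-dual volume of the image of $L$ in $\g/\g_\xi$. The dual of that lattice is spanned by the $\varpi^{a_i}X_i$ and $\varpi^{a_i}Y_i$, which gives (3).
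\end{proof}

The following lemma is the source of integrality in both descents.

\begin{lemma}\label{lem:ind}
Let $M\lhd L$, and let $N$ be as in \eqref{eq:N}. There is a finite subset $E\subset\xi+M^\perp$ containing $\xi$ such that
$$m(M,\xi)=\sum_{\eta\in E}k_\eta\,m(L,\eta)$$
with positive integers $k_\eta$. If $N\subset M$, then $m(M,\xi)=m(L,\xi)$.
\end{lemma}
\begin{proof}
Let $E\ni\xi$ represent the orbits of $\exp N$ on $(\xi+M^\perp)/L^\perp$. The orbit of $\eta$ has $[N:L(\eta)]$ elements, so the identity holds with the rational numbers
$$k_\eta=d(M,\xi)\,[N:L(\eta)]/d(L,\eta).$$
The pairing $\chi(\eta([X,Y]))$ is non-degenerate on $L/L(\eta)$. In this group the image $\bar N$ of $N$ is the orthogonal of the image $\bar M$ of $M$. Hence $d(L,\eta)^2=|\bar M||\bar N|$, while $d(M,\xi)^2=[M:M\cap N]=[\bar M:\bar M\cap\bar N]$. Therefore $k_\eta^2=[\bar N:\bar M\cap\bar N]$, and $k_\eta$ is an integer.

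If $N\subset M$, then $k_\eta=1$. In that case each orbit has $|\bar N|=[L:M]$ elements, so there is only one orbit.
\end{proof}

\subsection{Multiplicities}
The next proposition is a form of Howe's Kirillov theory \cite{How77}; see also \cite{JZ,BS}. We include a proof in order to cover the exact cases needed. The twist used for $p=2$ follows an idea of Varma \cite{Var}.

\begin{proposition}\label{prop:kir}
Suppose that $L$ is small, or that $L$ is good and $p\ge e_F\dim\mathbb G+2$. As $\sigma$ runs over the irreducible representations of $K_L$, the linear forms $T\mapsto\langle\theta_\sigma,\Theta_T\rangle$ on $J$ are exactly the forms $m(L,\xi)$ with $\xi\in\g^*$.
\end{proposition}
\begin{proof}
Identify functions on $L$ with functions on $K_L$. Put $\Phi_\xi=d(L,\xi)^{-1}\sum_\eta\chi_\eta$, where $\eta$ runs over the $K_L$-orbit of $\xi$ in $\g^*/L^\perp$. The distinct $\Phi_\xi$ form an orthonormal basis of the smooth class functions on $K_L$. Since $\langle\chi_\eta,\Theta_T\rangle=T(\eta+L^\perp)$, we have
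\begin{equation}\label{eq:Phi}
\langle\Phi_\xi,\Theta_T\rangle=m(L,\xi)(T).
\end{equation}

\emph{Polarisations.} Vergne's construction gives a Lie sublattice $P\subset L$ that is its own orthogonal in $L$ for the form $\xi([X,Y])\bmod\p$. We recall it. By Engel's theorem there are ideals $L=I_0\supset\dots\supset I_n$, with quotients of length one, such that $\xi([L,I_n])\subset\p$. Put $P_j=\sum_{i\ge j}I_i(\xi)$ and $P=P_0$. The Jacobi identity gives $[I_i(\xi),I_j(\xi)]\subset I_j(\xi)$ for $i\le j$, so $P$ is a Lie lattice.

By descending induction, $P_j$ is its own orthogonal in $I_j$. This is clear if $I_j=I_{j+1}+I_j(\xi)$. Otherwise the orthogonal of $I_{j+1}$ in $I_j$ is cyclic modulo $I_j(\xi)$, hence isotropic, hence contained in $I_{j+1}$. It is then $I_{j+1}(\xi)\subset P_{j+1}$, so the orthogonal of $P_j=P_{j+1}$ lies in $I_{j+1}$, as required.

If $L$ is small, we apply this construction to $(p^{-3}L,p^6\xi)$ and multiply the result by $p^3$, so that $[P,P]\subset p^3P$. In both cases, Lemma \ref{lem:est} and the bounds in its proof show that $P$ is good and that
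\begin{equation}\label{eq:CH}
X*Y\in X+Y+\tfrac12[X,Y]+[P,P]\qquad(X,Y\in P).
\end{equation}
The group $K_P$ preserves $\xi+P^\perp$. It acts transitively on $(\xi+P^\perp)/L^\perp$, because the orbit of $\xi$ has $[P:L(\xi)]=[L:P]=d(L,\xi)$ elements. We also have $1_P\chi_\xi=[L:P]^{-1}\sum\chi_\eta$, summed over $(\xi+P^\perp)/L^\perp$. It follows that the class function induced from $\chi_\xi|_{K_P}$ to $K_L$ is $\Phi_\xi$.

\emph{Odd $p$.} By \eqref{eq:CH}, $\chi_\xi$ is a homomorphism on $K_P$. So $\Phi_\xi$ is a character of norm one. The $\Phi_\xi$ are therefore the irreducible characters of $K_L$, and \eqref{eq:Phi} completes the proof.

\emph{The case $p=2$.} Here $L$ is small. The bicharacter $\beta(X,Y)=\chi(\frac12\xi([X,Y]))$ of $P$ takes values $\pm1$, so it is symmetric. Let $A$ be the quotient of $P$ by the radical of $\beta$, which contains $2P$. A symmetric cocycle with values in the unit circle is a coboundary. So there is a function $\gamma$ on $A$ with $|\gamma|=1$ and $\gamma(X+Y)=\gamma(X)\gamma(Y)\beta(X,Y)$. By \eqref{eq:CH}, $\gamma\chi_\xi$ is a homomorphism on $K_P$. Let $\theta$ be the induced character of $K_L$.

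Write $\gamma=\sum_{Y\in A}b_Y\beta(Y,\cdot)$, so that $\sum b_Y=\gamma(0)=1$. For $Y\in P$, the element $g_Y=\exp(-Y/2)$ preserves $P$ and $L$. For $j\ge2$ we have $(\ad Y/2)^jP/j!\subset[P,P]$, so $\chi_{g_Y\xi}=\beta(Y,\cdot)\chi_\xi$ on $P$. Therefore
$$\theta=\sum_{Y\in A}b_Y\Phi_{g_Y\xi}.$$
The map $Y\mapsto g_Y$ induces an isomorphism $P/2P\cong K_{P/2}/K_P$. So $\Phi_{g_Y\xi}=\Phi_{g_{Y'}\xi}$ exactly when $Y-Y'$ lies in a certain subgroup $B\subset A$. Hence $\langle\theta,\theta\rangle=\sum_{C\in A/B}|\sum_{Y\in C}b_Y|^2$. By Parseval's identity this is the mean of $|\gamma|^2$ over the $\beta$-orthogonal of $B$, which is $1$.

Thus $\theta$ is irreducible, and $\langle\theta,\Theta_T\rangle=m(L,\xi)(T)$ by \eqref{eq:Phi}. Finally, $\theta$ and $\Phi_\xi$ have the same average under conjugation by $K_{L/2}$. These averages span the smooth $K_{L/2}$-invariant functions on $K_L$. So every irreducible character is $K_{L/2}$-conjugate to some $\theta$, and has the same multiplicity in $\Theta_T$.
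\end{proof}

We also need the test functions of M\oe glin and Waldspurger \cite{MW}. Let $e\in\cO$, and write $\g=\g_e\oplus\mathfrak v$. Let $R$ be the sum of a lattice in $\g_e$ and a lattice in $\mathfrak v$ that is self-dual for $\chi(e([X,Y]))$. Put
$$U_{\cO,n}=\varpi^{-2n}(e+\varpi^nR^\perp).$$
All exponents of $(\varpi^nR,\varpi^{-2n}e)$ vanish, so $m(\varpi^nR,\varpi^{-2n}e)(T)=T(U_{\cO,n})$.

\begin{lemma}\label{lem:MW}
\leavevmode
\begin{enumerate}
\item For large $n$ we have $\mu_\cO(U_{\cO,n})=1$, and $\mu_{\cO'}(U_{\cO,n})=0$ unless $\cO'\ge\cO$.
\item If $\Theta_T$ is a virtual character (resp.\ a character) of some compact open subgroup, then $T(U_{\cO,n})$ lies in $\Z$ (resp.\ $\mathbb N_0$) for large $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sets $e+\varpi^nR^\perp$ shrink to $e$, which gives the vanishing in (1). Every point of $\cO$ near $e$ is $\exp(X)e$ with $X\in\mathfrak v$ near $0$. For such $X$, the elements $\exp(X)e-e$ and $\ad^*(X)e$ have the same size in the norm with unit ball $R^\perp$. By self-duality, $\ad^*(X)e\in\varpi^nR^\perp$ if and only if $X\in\varpi^nR$. So for large $n$, the set $U_{\cO,n}\cap\cO$ is the $K_{\varpi^nR}$-orbit of $\varpi^{-2n}e$. It has measure $1$ by Lemma \ref{lem:orbit}. Part (2) is Proposition \ref{prop:kir} for the small lattice $\varpi^nR$.
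\end{proof}

\section{The integral basis of nilpotent measures}
In this section we deal with the primes other than $p$. The proof recovers along the way the rationality of nilpotent orbital integrals, due to Assem \cite{Ass} (see also \cite[Appendix A]{TsA}).

\begin{proposition}\label{prop:basis}
Each $\mu_\cO$ takes rational values on compact open sets. There is a unique measure $\nu_\cO$ of the form \eqref{eq:nu} that takes values in $\Z[1/p]$ on compact open sets.
\end{proposition}
\begin{proof}
Let $\xi$ lie in a nilpotent orbit $\cO'$, and let $K$ be an open pro-$p$ subgroup of $G$. If $K'\subset K$ is open, then $\mu_{\cO'}(K\xi)/\mu_{\cO'}(K'\xi)=[K:K']/[K_\xi:K'_\xi]$. By Lemma \ref{lem:orbit}(3) it follows that $\mu_{\cO'}(K\xi)\in p^\Z$. Every compact open subset of $\cO'$ is a finite disjoint union of such orbits, so its measure lies in $\Z[1/p]$.

Next let $A$ be a $\Z[1/p]$-module. Let $S$ be a $G$-invariant, finitely additive, $A$-valued function on the compact open subsets of $\cO'$. We claim that $S=\mu_{\cO'}\cdot a$ for a unique $a\in A$. Consider $a=\mu_{\cO'}(K\xi)^{-1}S(K\xi)$. If $K'$ is open and normal in $K$, then $K\xi$ is a disjoint union of translates of $K'\xi$, and their number is a power of $p$. So replacing $K$ by $K'$ does not change $a$. Hence $a$ is independent of $K$, and by invariance it is independent of $\xi$. This proves the claim.

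List the orbits below $\cO$ as $\cO_1,\dots,\cO_l$, in order of non-increasing dimension and omitting $\cO$ itself. The sets $Y_i=\cN\setminus\bigcup_{j>i}\cO_j$ are open in $\cN$, and $\cO_i$ is closed in $Y_i$. We look for real numbers $a_i$ such that $T_i=\mu_\cO+\sum_{j\le i}a_j\mu_{\cO_j}$ takes values in $\Z[1/p]$ on compact open subsets of $Y_i$. This holds for $i=0$, since $\cO$ is closed in $Y_0$.

Suppose that it holds for $i-1$. For $C\subset Y_i$ compact open, the class of $T_{i-1}(C)$ in $\mathbb R/\Z[1/p]$ depends only on $C\cap\cO_i$. Every compact open subset of $\cO_i$ is such an intersection. By the claim, this class equals $\mu_{\cO_i}(C)\cdot a$ for a unique $a\in\mathbb R/\Z[1/p]$. So $T_i$ has the required property if and only if $a_i\equiv-a$.

Any such choices give a $\Z[1/p]$-valued measure $T_l$. For compact open $C$, the numbers $T_l(\varpi^{-2k}C)$ are then rational for all $k\geq0$. By \eqref{eq:hom} and the invertibility of a Vandermonde matrix, each homogeneous component of $T_l$ is rational on $C$. The top component is $\mu_\cO$, and this proves the first assertion for every orbit.

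Now repeat the construction. If $a_1,\dots,a_{i-1}$ are rational, then $a\in\mathbb Q/\Z[1/p]$. Each such class has exactly one representative in $\Z_{(p)}\cap[0,1)$. This gives existence and uniqueness.
\end{proof}

\begin{definition}
Let $\Lambda=\bigoplus_\cO\Z\nu_\cO\subset J$.
\end{definition}

By \eqref{eq:nu}, the $\mu_\cO$ and the $\nu_\cO$ span the same $\Z_{(p)}$-module.

\section{The expansion on small compact open subgroups}
\subsection{An integral form of Howe's finiteness theorem}

\begin{proposition}\label{prop:howe}
There are a small lattice $L$ and a finite set $\Xi\subset\g^*$ such that every $m(L,\xi)$ is an $\mathbb N_0$-linear combination of the forms $m(L,\eta)$ with $\eta\in\Xi$.
\end{proposition}
\begin{proof}
Fix $x\in\mathscr B$. Put $L_0=\g_{x,0}$ and $\|\xi\|=\max_{X\in L_0}|\xi(X)|$.

Let $e\in\cN$ with $\|e\|=1$. The Jacobson--Morozov theorem gives a parabolic subgroup $Q$ whose Lie algebra $\mathfrak q$ satisfies $\g_e\subset\mathfrak q$ and $e(\mathfrak q)=0$. By the Iwasawa decomposition, $Q$ contains a maximal split torus $S$ whose apartment contains $x$. The lattice $L_0$ is the sum of its intersections with the weight spaces of $S$. Choose a cocharacter $\lambda$ of $S$ such that $\mathfrak q$ is the sum of its non-negative weight spaces. For large $k$, the element $g=\lambda(\varpi^k)$ satisfies
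$$\|ge\|<1,\qquad g(L_0\cap\g_e)\subset L_0.$$
In particular $\ad^*(X)e$ does not vanish for $X$ in the compact set $L_0\setminus g^{-1}L_0$.

The inequality $\|ge\|<1$, and a positive lower bound for $\|\ad^*(X)e\|$ on this set, persist in a neighbourhood of $e$. The unit sphere of $\cN$ is compact. So there are a finite set $\Gamma\subset G$ and $\epsilon>0$ such that every non-zero $\xi\in\cN$ has some $g\in\Gamma$ with
\begin{equation}\label{eq:contract}
\|g\xi\|<\|\xi\|,\qquad\|\ad^*(X)\xi\|\ge\epsilon\|\xi\|\quad\text{for all }X\in L_0\setminus g^{-1}L_0.
\end{equation}

Put $L=\varpi^nL_0$ and $M_g=L\cap g^{-1}L$. By Lemma \ref{lem:est} we may fix $n$ so that $L$ is small, and so that $M_g\lhd L$ and $M_g\lhd g^{-1}L$ for all $g\in\Gamma$.

Let $\xi\in\cN$ have sufficiently large norm, and choose $g$ as in \eqref{eq:contract}. For $X\in L\setminus M_g$ we have $\|\ad^*(X)\xi\|\ge\epsilon q^{-n}\|\xi\|$. So $\ad^*(X)\xi$ lies outside the bounded set $M_g^\perp$. The two parts of Lemma \ref{lem:ind} now give
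$$m(L,\xi)=m(M_g,\xi)=\sum_\eta k_\eta\,m(g^{-1}L,\eta)=\sum_\eta k_\eta\,m(L,g\eta),$$
with $\eta\in\xi+M_g^\perp$. Each coset $g\eta+L^\perp$ lies in $g\xi+gM_g^\perp$, so its elements have norm less than $\|\xi\|$. If the coset misses $\cN$, its term is zero. Otherwise we may replace $g\eta$ by a nilpotent element of the coset.

Since norms lie in $q^\Z$, induction reduces us to $\xi$ in a fixed bounded set. Such a set meets only finitely many cosets of $L^\perp$.
\end{proof}

Fix such a lattice $L$, and put $L_n=\varpi^{2n}L$. These lattices are small for $n\geq0$. The proposition bounds the powers of $p$ in the denominators, and dilation removes them.

\begin{proposition}\label{prop:pint}
There is an $n_0$ such that $m(L_n,\xi)(T)\in\Z$ for all $n\ge n_0$, all $\xi\in\g^*$ and all $T\in\Lambda$.
\end{proposition}
\begin{proof}
These numbers lie in $\Z[1/p]$ by Proposition \ref{prop:basis}. It therefore suffices to show that $m(L_n,\varpi^{-2n}\xi)(\mu_\cO)\in\Z_{(p)}$ for all $\xi$ and $\cO$. By Propositions \ref{prop:basis} and \ref{prop:howe}, there is an $n_0\geq0$ such that
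$$q^{2n_0}\,m(L,\xi)(\mu_\cO)\in\Z_{(p)}\qquad\text{for all }\xi\text{ and }\cO.$$

Let $n\ge n_0$. We may assume that $\xi+L^\perp$ meets $\cO$. Let $\eta$ be a point of the intersection, and let $a_i$, $1\le i\le\frac12\dim\cO$, be the exponents of $(L,\eta)$. The exponents of $(L_n,\varpi^{-2n}\eta)$ are $a_i-2n$. By \eqref{eq:hom},
$$m(L_n,\varpi^{-2n}\xi)(\mu_\cO)=m(L,\xi)(\mu_\cO)\prod_iq^{\max(a_i,2n)-\max(a_i,0)}.$$
Each factor of the product is an integer. If some $\eta$ has a negative exponent, one factor equals $q^{2n}$ and we are done.

Otherwise, Lemma \ref{lem:orbit}(3) shows that every $K_L$-orbit in $\cO\cap(K_L\xi+L^\perp)$ has measure $d(L,\xi)$. By Lemma \ref{lem:orbit}(2), $m(L,\xi)(\mu_\cO)$ is then the number of these orbits, which is an integer.
\end{proof}

\subsection{Main theorem}
Write $T=\sum c_\cO\mu_\cO=\sum n_\cO\nu_\cO$. Call $\cO$ a \emph{leading orbit} of $T$ if it is maximal subject to $c_\cO\ne0$. By \eqref{eq:nu} this is the same as being maximal subject to $n_\cO\ne0$, and then $c_\cO=n_\cO$.

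\begin{theorem}\label{thm:main}
Let $K=K_{L_{n_0}}$ and $T\in J$. The following are equivalent:
\begin{enumerate}
\item $T\in\Lambda$;
\item $\Theta_T$ is a virtual character of $K$;
\item $\Theta_T$ is a virtual character of some compact open subgroup.
\end{enumerate}
Moreover, $\Theta_T$ is a character of some compact open subgroup if and only if $T\in\Lambda$ and $c_\cO>0$ for every leading orbit $\cO$ of $T$.
\end{theorem}
\begin{proof}
Propositions \ref{prop:pint} and \ref{prop:kir} show that (1) implies (2), and clearly (2) implies (3).

Assume (3). Apply Lemma \ref{lem:MW} to $T$ and to each $\nu_{\cO'}$, which we now know to satisfy (2). For large $n$, the matrix $(\nu_{\cO'}(U_{\cO,n}))$ is unitriangular with integer entries, and the numbers
$$T(U_{\cO,n})=\sum_{\cO'}n_{\cO'}\,\nu_{\cO'}(U_{\cO,n})$$
are integers. Hence all $n_{\cO'}$ are integers.

If $\Theta_T$ is a character and $\cO$ is a leading orbit, then $c_\cO=T(U_{\cO,n})\geq0$ for large $n$. So $c_\cO>0$.

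Conversely, let $T\in\Lambda$ have positive leading coefficients. Put $T_n=\sum q^{n\dim\cO}c_\cO\mu_\cO$. By \eqref{eq:hom}, the numbers $m(L_n,\varpi^{-2n}\xi)(T)$ and $m(L,\xi)(T_n)$ have the same sign.

Fix $\xi\in\Xi$. Consider the orbits with $c_\cO\neq0$ that meet the open set $\xi+L^\perp$. Any orbit above one of them also meets this set. So those of largest dimension are leading orbits, and $m(L,\xi)(T_n)\ge0$ for large $n$.

Since $\Xi$ is finite, a single $n\geq n_0$ works for all $\xi\in\Xi$. By Proposition \ref{prop:howe} it works for all $\xi\in\g^*$. Propositions \ref{prop:pint} and \ref{prop:kir} now show that $\Theta_T$ is a character of $K_{L_n}$.
\end{proof}

\begin{corollary}\label{cor:branch}
Each $\Theta_{\nu_\cO}$ is the character of an admissible representation $\tau_\cO$ of $K$. For every $\pi$ of finite length we have $T_\pi=\sum n_\cO(\pi)\nu_\cO$ with $n_\cO(\pi)\in\Z$, and Theorem \ref{thm:A} holds.
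\end{corollary}
\begin{proof}
The multiplicities in $\Theta_{\nu_\cO}$ are integers by the theorem. They are non-negative by Proposition \ref{prop:kir}, since $\nu_\cO$ is a positive measure. On a small enough subgroup, $\Theta_{T_\pi}$ is the character of $\pi$, so $T_\pi\in\Lambda$. The integers are unique because the numbers $T(U_{\cO,n})$, for large $n$, depend only on the germ of $\Theta_T$ and determine $T$.
\end{proof}

\begin{corollary}\label{cor:denom}
Let $T=\sum c_\cO\mu_\cO\in\Lambda$. Fix $\cO$ and put $\Delta=\{\dim\cO'-\dim\cO:\cO'>\cO,\ c_{\cO'}\ne0\}$. Then $c_\cO\prod_{j\in\Delta}(q^j-1)\in\Z$.
\end{corollary}
\begin{proof}
Let $U=U_{\cO,n}$ with $n$ large. By Lemma \ref{lem:MW} and \eqref{eq:hom},
$$z_k:=q^{-k\dim\cO}T(\varpi^{-2k}U)=c_\cO+\sum_{\cO'>\cO}c_{\cO'}\mu_{\cO'}(U)\,q^{k(\dim\cO'-\dim\cO)}.$$
Write $\prod_{j\in\Delta}(q^j-t)=\sum_kb_kt^k$. Then $\sum_kb_kz_k=c_\cO\prod_{j\in\Delta}(q^j-1)$. The left side lies in $\Z[1/p]$ and the right side lies in $\Z_{(p)}$. So both are integers.
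\end{proof}

\begin{corollary}
\leavevmode
\begin{enumerate}
\item There are finitely many irreducible representations of $G$ such that every representation of finite length agrees, on some compact open subgroup, with an integer combination of them.
\item Let $\pi_1,\pi_2$ have finite length. Then $\pi_1|_{K'}$ embeds in $\pi_2|_{K'}$ for some compact open subgroup $K'$ if and only if $c_\cO(\pi_1)<c_\cO(\pi_2)$ for every $\cO$ that is maximal subject to $c_\cO(\pi_1)\ne c_\cO(\pi_2)$.
\end{enumerate}
\end{corollary}
\begin{proof}
The subgroup of $\Lambda$ generated by the $T_\pi$ is finitely generated, which gives (1). For (2), apply the last part of Theorem \ref{thm:main} to $T_{\pi_2}-T_{\pi_1}$.
\end{proof}

\section{The expansion on Moy--Prasad subgroups}
\subsection{Preliminaries}
The following is in force throughout this section.

\begin{hypothesis}\label{hyp:p}
\leavevmode
\begin{enumerate}
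\item $p\ge e_F\dim\mathbb G+2$.
\item We can take $\mathfrak U=\bigcup_x\g_{x,0^+}$. Each $\g_{x,0^+}$ is good, and $\exp\g_{x,r}=G_{x,r}$ for $r>0$.
\item There is a non-degenerate invariant symmetric form on $\g$ that identifies $\g^*_{x,r}$ with $\g_{x,r}$ for all $x$ and $r$.
\item The hypotheses of \cite{DeBa} and \cite[\S4]{DeBb} hold.
\end{enumerate}
\end{hypothesis}

These conditions hold once $p$ exceeds a bound depending on $e_F$ and the absolute root datum; see \cite[Lemma 3.2]{BM} and \cite[Proposition 4.1]{AR}. The Campbell--Hausdorff identity required in (2) follows from the estimates of Lemma \ref{lem:est}, applied in a faithful representation of bounded dimension.

We identify $\g^*$ with $\g$, so that $(\g_{x,r^+})^\perp=\g_{x,-r}$. An $\mathfrak{sl}_2$-triple $(e,h,f)$, possibly zero, determines a cocharacter $\lambda$ and a grading $\g=\bigoplus_j\g(j)$. The centralisers satisfy $\g^e\subset\g(\ge0)$ and $\g^f\subset\g(\le0)$. We write $\g_{x,r}(j)=\g_{x,r}\cap\g(j)$ and $\g^f_{x,r}=\g_{x,r}\cap\g^f$, and similarly for $\g^e$.

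\begin{definition}
The triple is \emph{adapted} to $(x,s)$ if $e\in\g_{x,-s}$, $f\in\g_{x,s}$, and $\lambda$ lies in a maximal split torus whose apartment contains $x$. In that case
\begin{equation}\label{eq:move}
\g_{x+t\lambda,r}=\bigoplus_j\g_{x,r-tj}(j),
\end{equation}
and the triple is also adapted to $(x+t\lambda,s-2t)$ for every real $t$.
\end{definition}

We use two theorems of DeBacker.
\begin{enumerate}
\item[(D1)] If $\pi$ is irreducible of depth $\rho$, its character equals $\Theta_{T_\pi}$ on every $G_{x,\rho^+}$ \cite[Theorem 3.5.2]{DeBa}.
\item[(D2)] If a coset in $\g_{x,-s}/\g_{x,(-s)^+}$ meets $\cN$, it contains the element $e$ of a triple adapted to $(x,s)$ \cite[\S\S4.3, 4.5]{DeBb}.
\end{enumerate}
A coset as in (D2) is called \emph{nilpotent}, and $Ge$ is its \emph{DeBacker lift}. The next lemma is essentially contained in \cite[\S5.2]{DeBb}.

\begin{lemma}\label{lem:sl2}
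Let $(e,h,f)$ be adapted to $(x,s)$.
\begin{enumerate}
\item For all $r$ we have $\g_{x,r-s}=[e,\g_{x,r}]\oplus\g^f_{x,r-s}$. Moreover $[e,X]\in\g_{x,r-s}$ if and only if $X\in\g_{x,r}+\g^e$.
\item If $\xi\in e+\g^f_{x,-s}$, every element of $\xi+\g_{x,(-s)^+}$ is $G_{x,0^+}$-conjugate to an element of $\xi+\g^f_{x,(-s)^+}$.
\item Every nilpotent element of $e+\g^f$ other than $e$ lies in an orbit strictly larger than $Ge$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The operator $D=\ad(e)\ad(f)$ is diagonalisable, with kernel $\g^f$ and image $[e,\g]$. Its non-zero eigenvalues are products of two positive integers less than $\dim\mathbb G$, so they are units. The projection onto $[e,\g]$ along $\g^f$ therefore lies in $D\,\Z_{(p)}[D]$, and it maps $\g_{x,r-s}$ into $[e,\g_{x,r}]$. Both assertions follow.

(2) Let $\xi'\in e+\g^f_{x,-s}$. Since $\xi'-e\in\g(\le0)$, part (1) and induction on the weight give $\g_{x,r-s}=[\xi',\g_{x,r}]+\g^f_{x,r-s}$. Suppose that $\eta\in\xi'+\g_{x,r-s}$ with $r>0$. Write $\eta=\xi'+[\xi',X]+Z$ accordingly. By Lemma \ref{lem:est}(2), $\exp(X)\eta\in\xi'+Z+\g_{x,2r-s}$. Start from $\xi'=\xi$, iterate, and pass to the limit.

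(3) The maps $t^2\Ad(\lambda(t^{-1}))$ preserve each nilpotent orbit, and they contract $e+\g^f$ to $e$ as $t\to0$. So every nilpotent orbit meeting $e+\g^f$ is $\ge Ge$. By transversality, $e$ is isolated in $Ge\cap(e+\g^f)$. By the contraction it is then the only point of this intersection.
\end{proof}

\subsection{Descent in the building}
Abbreviate $m(\g_{x,0^+},\xi)$ to $m(x,\xi)$. For linear forms on $J$, write $\alpha\succeq\beta$ if $\alpha-\beta$ is a finite sum of forms $m(y,\eta)$. Call $m(x,e)$ \emph{basic} if $e$ belongs to a triple adapted to $(x,s)$ for some $s>0$.

\begin{proposition}\label{prop:descent}
\leavevmode
\begin{enumerate}
\item Every $m(x,\xi)$ is a finite sum of basic forms.
\item If $m(x,e)$ is basic, then $m(x,\varpi^{-2n}e)\succeq m(x,e)$ for all $n\ge0$.
\item If $m(x,e)$ is basic, then $m(x,e)(\mu_{Ge})=1$.
\end{enumerate}
\end{proposition}
\begin{proof}
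Let $(e,h,f)$ be adapted to $(x,s)$ with $s>0$. Put $x_t=x+t\lambda$ and $s_t=s-2t$, and let
$$V_t=\g^f_{x_t,-s_t}=\bigoplus_{j\le0}\g^f_{x,-s+(2-j)t}(j),\qquad V_t^+=\g^f_{x_t,(-s_t)^+}.$$
Choose $0=t_0<\dots<t_{l+1}=s/2$ so that $\g_{x_t,0^+}$ and $V_t$ are constant on each interval $(t_i,t_{i+1})$. Then $V^+_{t_i}=V_{t_{i+1}}$. Let $y_i=x_t$ for some $t\in(t_i,t_{i+1})$. By \eqref{eq:move},
$$\g_{y_i,0^+}=\g_{x_{t_i},0^+}+\g_{x_{t_i},0}(>0)=\g_{x_{t_{i+1}},0^+}+\g_{x_{t_{i+1}},0}(<0).$$
By Lemma \ref{lem:est}(2), we have $\g_{x_{t_i},0^+}\lhd\g_{y_i,0^+}$ and $\g_{x_{t_{i+1}},0^+}\lhd\g_{y_i,0^+}$. We establish three moves.

\emph{(a) If $\xi\in e+V^+_{t_i}$, then $m(x_{t_i},\xi)$ is a sum of forms $m(y_i,\eta)$ with $\eta\in e+V_{t_{i+1}}$, and $m(y_i,\xi)$ is one of the terms.}
Lemma \ref{lem:ind} gives such a sum with $\eta\in\xi+\g_{x_{t_i},0}$. Since $s_{t_i}>0$, Lemma \ref{lem:sl2}(2) conjugates each $\eta$ into $e+V_{t_i}^+$ by an element of $G_{x_{t_i},0^+}\subset G_{y_i,0^+}$. This does not change $m(y_i,\eta)$.

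\emph{(b) If $i<l$ and $\eta\in e+V_{t_{i+1}}$, then $m(y_i,\eta)=m(x_{t_{i+1}},\eta)$.}
Write $z=x_{t_{i+1}}$ and $s'=s_{t_{i+1}}>0$. By Lemma \ref{lem:ind}, it suffices to show that if $X\in\g_{y_i,0^+}$ and $[X,\eta]\in\g_{z,0}$, then $X\in\g_{z,0^+}$. If not, let $j$ be the largest weight with $X_j\notin\g_{z,0^+}$. Then $j<0$. Modulo $\g_{z,(-s')^+}$, the weight $j+2$ component of $[X,\eta]$ is $[X_j,e]$. Hence $[X_j,e]\in\g_{z,(-s')^+}$. Since $\g^e\subset\g(\geq0)$, Lemma \ref{lem:sl2}(1) gives $X_j\in\g_{z,0^+}$, a contradiction.

\emph{(c) If $\eta\in e+V_{s/2}$, then $m(y_l,\eta)$ equals the basic form $m(y_l,e)$.}
Indeed $V_{s/2}\subset\g_{y_l,0}$ by \eqref{eq:move}.

We now prove (1). If $\xi\in\g_{x,0}$, then $m(x,\xi)=m(x,0)$ is basic. Otherwise $\xi\in\g_{x,-s}\setminus\g_{x,(-s)^+}$ for some $s>0$. Let $\delta(x,\xi)$ be the least dimension of a nilpotent orbit meeting $\xi+\g_{x,(-s)^+}$. If there is no such orbit, put $\delta(x,\xi)=\infty$; in that case $m(x,\xi)=0$. We use descending induction on $\delta$.

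By (D2) and Lemma \ref{lem:sl2}(2) we may assume that $\xi\in e+V_0^+$ for an adapted triple. By Lemma \ref{lem:sl2}(2) and (3), $\delta(x,\xi)=\dim Ge$. Apply (a) and (b) alternately. Suppose that a term $m(x_{t_{i+1}},\eta)$ appears with $\eta\in e+V_{t_{i+1}}$ but $\eta\notin e+V^+_{t_{i+1}}$. By Lemma \ref{lem:sl2}(1), $\eta$ has depth exactly $-s_{t_{i+1}}$ at $x_{t_{i+1}}$. By parts (2) and (3) of that lemma, $\delta(x_{t_{i+1}},\eta)>\dim Ge$. So the induction hypothesis applies to this term. The other terms continue along the path, and they end as basic forms by (c).

For (2) it suffices to treat $n=1$. The triple $(\varpi^{-2}e,h,\varpi^2f)$ is adapted to $(x,s+2)$. Apply (a) and (b) to this triple, with $1$ among the $t_i$. This gives $m(x,\varpi^{-2}e)\succeq m(x+\lambda,\varpi^{-2}e)$. Conjugation by $\lambda(\varpi)$ identifies the last form with $m(x,e)$.

For (3), Lemma \ref{lem:sl2}(2) and (3) show that $Ge$ meets $G_{x,0^+}e+\g_{x,0}$ in the single orbit $G_{x,0^+}e$. By Lemma \ref{lem:sl2}(1), the dual of the image of $\g_{x,0^+}$ in $\g/\g^e$ is the image of $\g_{x,s}\subset\g_{x,0^+}$. So all exponents of $(\g_{x,0^+},e)$ are non-negative, and Lemma \ref{lem:orbit} gives the result.
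\end{proof}

\begin{theorem}\label{thm:sharp}
For every $x\in\mathscr B$ and every $\cO$, the distribution $\Theta_{\nu_\cO}$ is the character of an admissible representation $\tau_{x,\cO}$ of $G_{x,0^+}$. If $\pi$ is irreducible of depth $\rho$, then $\pi$ and $\sum_\cO n_\cO(\pi)\tau_{x,\cO}$ have the same restriction to $G_{x,\rho^+}$.
\end{theorem}
\begin{proof}
The second assertion follows from the first and (D1). Since $\nu_\cO$ is positive, Propositions \ref{prop:kir} and \ref{prop:descent}(1) reduce the first to showing that every basic form $m(x,e)$ is integral on $\Lambda$. We use descending induction on the orbit $\cO=Ge$.

Let $w=m(\varpi^nR,\varpi^{-2n}e)$ be the form $T\mapsto T(U_{\cO,n})$ attached to $e$. Take $n$ so large that Lemma \ref{lem:MW}(1) holds, that $\varpi^nR$ is a Lie sublattice of $\g_{x,0^+}$, and that $w$ is integral on $\Lambda$. The last condition can be met by Theorem \ref{thm:main} and Lemma \ref{lem:MW}(2).

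Let $r_1<r_2<\cdots$ be the positive jumps of the filtration at $x$, and put $M_j=\varpi^nR+\g_{x,r_j}$. Then $M_1=\g_{x,0^+}$, and $M_j=\varpi^nR$ for large $j$. By Lemma \ref{lem:est}(2), $M_{j+1}\lhd M_j$. Repeated use of Lemma \ref{lem:ind}, followed by Proposition \ref{prop:descent}(2), gives
$$w\succeq m(x,\varpi^{-2n}e)\succeq m(x,e).$$
So $w=m(x,e)+\sum_im(y_i,e_i)$, where the forms $m(y_i,e_i)$ are basic.

All these forms are non-negative on each $\mu_{\cO'}$, and $m(y_i,e_i)(\mu_{Ge_i})=1$. On the other hand $w(\mu_{\cO'})=0$ unless $\cO'\ge\cO$, and $w(\mu_\cO)=1=m(x,e)(\mu_\cO)$. Hence $Ge_i>\cO$ for every $i$. By induction each $m(y_i,e_i)$ is integral on $\Lambda$, and therefore so is $m(x,e)$.
\end{proof}

\subsection{The coefficients in terms of finite fields}
Let $\pi$ be irreducible of depth $\rho$, and let $r>0$ with $r\ge\rho$. Let $\underline e\in\ug_{x,-r}$ be nilpotent. Lift it to a triple adapted to $(x,r)$, and put $\cO=Ge$. For fixed $r$, every nilpotent orbit arises in this way \cite[Theorem 5.6.1]{DeBb}.

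Put $\Sigma=\underline e+\ug_{x,-r}(\le0)$. Each $\xi\in\Sigma$ defines a character $\chi_{\varpi^{-2k}\xi}\circ\log$ of $G_{x,r+2k}$. Let $W_k$ be the sum of the multiplicities of these characters in $\pi$. With dimensions taken over $\mathbb F_q$, put
\begin{equation}\label{eq:kappa}
\kappa=\dim\ug_{x,0}(\ge2)+\frac12\sum_{0<t<r}\dim[\underline e,\ug_{x,t}].
\end{equation}

\begin{theorem}\label{thm:formula}
Let $2b=\dim\mathbb G-\operatorname{rank}\mathbb G-\dim\cO$. There is a polynomial $H\in\mathbb Q[t]$ of degree at most $b$ such that
$$q^{-\kappa-k\dim\cO}W_k=H(q^{2k})\quad\text{for all }k\ge0,\qquad H(0)=c_\cO(\pi).$$
Consequently \eqref{eq:formula} holds, and $q^{-\kappa-k\dim\cO}W_k$ converges to $c_\cO(\pi)$ in $\mathbb Q_p$.
\end{theorem}
\begin{proof}
Let $y=x-\epsilon\lambda$ with $\epsilon>0$ small. By \eqref{eq:move},
$$\g_{y,r^+}=\g_{x,r^+}+\g_{x,r}(<0),\qquad\g_{y,2\epsilon}=\g_{x,0^+}+\g_{x,0}(\le-2),$$
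and the preimage of $\Sigma$ in $\g_{x,-r}$ is $U=e+\g_{y,-r}$. So the characters counted by $W_k$ are exactly the extensions of the character $\chi_{\varpi^{-2k}e}\circ\log$ of $G_{y,(r+2k)^+}$. By (D1),
\begin{equation}\label{eq:W}
W_k=T_\pi(\varpi^{-2k}U)=\sum_{\cO'}c_{\cO'}(\pi)\,\mu_{\cO'}(U)\,q^{k\dim\cO'}.
\end{equation}

The triple is adapted to $(y,r+2\epsilon)$. By Lemma \ref{lem:sl2}, only orbits $\cO'\ge\cO$ meet $U$, and $U\cap\cO\subset G_{y,0^+}e$. By Lemmas \ref{lem:orbit}(1) and \ref{lem:sl2}(1), the stabiliser of $U$ in $G_{y,0^+}$ is $K_N$, where $N=\g_{y,2\epsilon}+\g^e_{y,0^+}$. Hence $U\cap\cO=K_Ne$.

Let $\bar N$ be the image of $N$ in $\g/\g^e$. By Lemma \ref{lem:sl2}(1), its dual lattice is the image of $\g_{y,r^+}$. The same lemma identifies the graded pieces of $\g/\g^e$, for the filtration at $x$, with the spaces $[\underline e,\ug_{x,t}]$. So the length of $\bar N$ modulo its dual is
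$$\dim[\underline e,\ug_{x,0}(\le-2)]+\sum_{0<t<r}\dim[\underline e,\ug_{x,t}]+\dim[\underline e,\ug_{x,r}(\ge0)].$$
The first term is $\dim\ug_{x,0}(\le-2)$ and the last is $\dim\ug_{x,0}(\ge2)$. These two spaces are dual to each other, so the length is $2\kappa$. By Lemma \ref{lem:orbit}(3), $\kappa$ is an integer and $\mu_\cO(U)=q^\kappa$.

For $\cO'>\cO$, the difference $\dim\cO'-\dim\cO$ lies in $\{2,4,\dots,2b\}$. So \eqref{eq:W} gives the polynomial $H$. It is rational by Proposition \ref{prop:basis} and Corollary \ref{cor:branch}, and the $p$-adic limit follows. Finally, the $q$-binomial theorem says that
$$\prod_{i=1}^b(q^{2i}-t)=\sum_{k=0}^b(-1)^kq^{(b-k)(b-k+1)}\binom bk_{q^2}t^k.$$
Replacing $t^k$ by $H(q^{2k})$ on the right kills every non-constant term of $H$. What remains is $H(0)\prod_{i=1}^b(q^{2i}-1)$, and this is \eqref{eq:formula}.
\end{proof}

\begin{remark}
The trace on $\pi$ of the Ciubotaru--Okada test function attached to $(x,r,\underline e)$ is a positive multiple of $W_0$. By \eqref{eq:W}, $W_0=0$ unless $\cO$ lies in the closure of an orbit of $\WF(\pi)$, and $W_0=q^\kappa c_\cO(\pi)$ if $\cO\in\WF(\pi)$. This recovers their description of $\WF(\pi)$, together with the values of the leading coefficients.
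\end{remark}

\section{Examples}\label{sec:ex}
\subsection{The lower terms in $\nu_\cO$}
Let $G=SL_2(F)$ with $p$ odd. Identify $\g^*$ with $\g$ by the trace form, and put $C=\mathfrak{sl}_2(\mathfrak O)$. Let $\cO$ be the orbit of $\left(\begin{smallmatrix}0&a\\0&0\end{smallmatrix}\right)$.

If $a$ is a unit, $\cO\cap(C\setminus\varpi^2C)$ consists of $(q^2-1)/2$ orbits of the first congruence subgroup, each of measure $q^{-1}$. By \eqref{eq:hom}, $\mu_\cO(C)=q/2$. If $a$ has valuation one, dilation by $\varpi$ gives $\mu_\cO(C)=1/2$. Hence
$$\nu_\cO=\mu_\cO+\tfrac12\mu_{\{0\}}$$
for all four regular orbits. By Theorem \ref{thm:main}, $\Theta_{\mu_\cO}$ is not a virtual character of any compact open subgroup.

\subsection{The denominators}
Let $G=Sp_4(F)$. Let $\pi$ be compactly induced from the inflation to $Sp_4(\mathfrak O)$ of the cuspidal unipotent representation of $Sp_4(\mathbb F_q)$, which has dimension $q(q-1)^2/2$.

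For a supercuspidal representation of a semisimple group, $c_{\{0\}}(\pi)$ is, up to sign, the formal degree of $\pi$ divided by that of the Steinberg representation \cite{HC,Rog}. If $Sp_4(\mathfrak O)$ has volume one, these degrees are $q(q-1)^2/2$ and $(q-1)(q^3-1)$. So
$$c_{\{0\}}(\pi)=\pm\frac{q}{2(q^2+q+1)}.$$
This lies in $\Z_{(p)}$ even when $p=2$, as Corollary \ref{cor:denom} requires. Its denominator divides $q^6-1$ and grows with $q$. No bound on the denominators can therefore depend on the root datum alone.

\end{document}
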